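# Poisson–Dirichlet cluster weights and the quenched local limit of random regular NAE-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random regular $k$-NAE-SAT, for large $k$, throughout the condensation regime. We prove that the relative sizes of the solution clusters converge to a Poisson–Dirichlet law, and that clusters which are not complements of each other are locally independent. This identifies the local limit of the uniform measure on solutions *conditional on the formula*. Sly and Sohn determined the averaged local limit and conjectured this stronger statement.

## 1. Introduction

### 1.1 Setting

Let $G$ be a random $d$-regular $k$-NAE-SAT formula on $n$ variables. The $nd$ half-edges at the variables are matched uniformly to the slots of $nd/k$ clauses, and each slot carries an independent uniform literal $L_e\in\{0,1\}$. Under an assignment $z$, the edge $e=(v,a)$ has *value* $z_v\oplus L_e$. A *solution* gives every clause edges of both values. Let $Z$ be the number of solutions.

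Throughout, $k\ge k_0$ for a large absolute constant $k_0$, and $d/k\in(\alpha_{\rm cond},\alpha_{\rm sat})$. In particular $d\le k2^k$. Let $\lambda=\lambda^\star\in(0,1)$ and $s^\star$ be the Parisi parameter and the free energy of [SSZ] (see [SS, §1.3]). Put
$$a_n=ns^\star-\tfrac1{2\lambda}\log n,\qquad \bar u=1-u .$$

By [SSZ, Proposition 1.2], the following recursion, started from $\mu=\frac12(\delta_0+\delta_1)$, converges in total variation to a fixed point $(\mu,\hat\mu)$.

* $\hat\mu$ is the law of $(1-\prod u_i)/\hat z$ under $\mu^{\otimes(k-1)}$ reweighted by $\hat z^\lambda$, where $\hat z=2-\prod u_i-\prod\bar u_i\in[1,2]$.
* $\mu$ is the law of $\prod s_i/\dot z$ under $\hat\mu^{\otimes(d-1)}$ reweighted by $\dot z^\lambda$, where $\dot z=\prod s_i+\prod\bar s_i$.

Both laws live on $\mathbb Q\cap[0,1]$ and are invariant under $u\mapsto\bar u$. Moreover $\mu((0,1))\le7\cdot2^{-k}$.

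A *gadget* $H$ is either one clause with its $k$ variables, or the ball $B_t$ of radius $2t\ge2$ about a variable in the $(d,k)$-regular tree. Let $\partial H$ be its set of leaves. For literals $L$ on $H$ and $m\in[0,1]^{\partial H}$, give each solution $z$ of $H$ the weight $\prod_{v\in\partial H}m_v^{z_v}\bar m_v^{1-z_v}$. Let $Z_H(L,m)$ be the total weight and $P_{L,m}$ the normalized measure. Define the probability law
$$\nu_H(L,m)\ \propto\ Z_H(L,m)^\lambda\prod_{v\in\partial H}\mu(m_v).$$
By symmetry, its $L$-marginal is the uniform law $\mathsf U$.

### 1.2 Previous results

Krzakala et al. [KMRSZ] predicted that cluster weights in the condensation regime are Poisson–Dirichlet. For the present model, the satisfiability threshold was found in [DSS] and the free energy in [SSZ]. Nam, Sly and Sohn [NSS1, NSS2] proved that boundedly many clusters carry most solutions and that the absolute overlap concentrates on two values. They left the law of the weights open.

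The local limit below condensation is due to [CKM]. Above it, the best result is that of Sly and Sohn [SS, Theorem 1.3]. For one uniform solution, the empirical law of literals and assignments over all copies of $B_t$ is within $O_P(n^{-1/2})$ of $\sum_m\nu_{B_t}(L,m)P_{L,m}(z)$. This averages over the formula's vertices and does not see the cluster weights. In [SS, §1.5] they conjecture the limit of the marginal conditional on the formula. They also note that the Poisson–Dirichlet law is open for every random CSP with one-step replica symmetry breaking.

A Poisson extremal process is known for the spherical pure $p$-spin model [SZ]. For diluted models, the structure theorems of Panchenko [P1, P2] concern positive temperature and rely on Ghirlanda–Guerra identities, which are enforced by perturbing the model. We use no perturbation.

### 1.3 Results

Fix any $\ell_n\to\infty$ with $\ell_n=o(n)$, for example $\ell_n=\log n$. Join two solutions if their Hamming distance is at most $\ell_n$, and call the connected components *clusters*. Complementing all variables maps a cluster $\mathcal C$ to a cluster $\bar{\mathcal C}$. Let $N_1\ge N_2\ge\cdots$ be the sizes of the distinct sets $\mathcal C\cup\bar{\mathcal C}$, and let $\mathcal C_i$ be a randomly chosen cluster of the $i$th set.

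Recall that $\mathrm{PD}(\lambda)$ is the law of the ranked weights $e^{h_i}/\sum_je^{h_j}$, where $\{h_i\}$ is a Poisson process of intensity $e^{-\lambda h}dh$.

**Theorem.** Let $k\ge k_0$ and $d/k\in(\alpha_{\rm cond},\alpha_{\rm sat})$.

**(A)** The sequence $(N_i/Z)_{i\ge1}$ converges in distribution in $\ell^1$ to $(w_i)\sim\mathrm{PD}(\lambda)$. The point processes $\sum_i\delta_{\log N_i-a_n}$ are tight. Every limit point is a Poisson process with a random intensity $We^{-\lambda h}dh$, where $0<W<\infty$ almost surely.

**(B)** Fix $t,p\ge1$ and take the radius-$2t$ balls about $p$ independent uniform variables. Let $L^1,\dots,L^p$ be their literals. Jointly with the weights and these literals, the marginals on these balls of the uniform measures on $\mathcal C_1,\mathcal C_2,\dots$ converge in distribution to
$$\bigotimes_{j\le p}P_{L^j,m^{ij}},\qquad i=1,2,\dots$$
Here the $L^j$ are independent and uniform. Given them, the $m^{ij}\sim\nu_{B_t}(\cdot\mid L^j)$ are independent. All of these are independent of $(w_i)$. The marginal of a uniform solution, conditional on $G$ and the balls, converges in distribution to
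$$\sum_{i\ge1}\frac{w_i}2\Big(\bigotimes_{j\le p}P_{L^j,m^{ij}}+\bigotimes_{j\le p}P_{L^j,\bar m^{ij}}\Big).\tag{1}$$

Part (A) proves the prediction of [KMRSZ] for this model. Formula (1) with $p=1$ is the conjecture of [SS, §1.5].

Since $p$ is arbitrary, (1) gives all moments of the joint empirical local law of any number of independent solutions. It therefore extends the limit in [SS, Theorem 1.3] from one solution to any fixed number. For example, $\mathbb E\sum w_i^2=1-\lambda$, so the overlap $\frac1n\sum_v(2z^1_v-1)(2z^2_v-1)$ converges in law to
$$\lambda\delta_0+\tfrac{1-\lambda}2(\delta_{q_\star}+\delta_{-q_\star}),\qquad q_\star=\int\big(2P_{L,m}(z_{\rm root}=1)-1\big)^2d\nu_{B_1}.$$

We do not claim a rate of convergence, and we do not identify the law of $W$.

**Method.** Rewiring finitely many clauses preserves the law of $G$. From this and the known one-cluster law we deduce pairwise independence of clusters (§5). The positivity used there is of the kind behind the interpolation method [FL]. A counting argument and Bessel's inequality upgrade this to mutual independence without higher moments (§6). A thinning identity then gives the Poisson structure (§7). Deriving Poisson statistics from invariance goes back to [Li, RA] and was used in [BL, SZ].

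## 2. Cells and known inputs

Fix a solution of any NAE formula. A set $S$ of variables is *locked* if each $v\in S$ has an edge $e=(v,a)$ such that all variables of $a$ lie in $S$ and the value of $e$ differs from that of every other edge of $a$. Unions of locked sets are locked.

The restriction of the solution to the largest locked set is its *frozen configuration*; this is the coarsening of [DSS, SS]. Variables in that set are *frozen*, and the others are *free*. For this set, edges and clauses as above are called *locking*. A clause has at most one locking edge. Non-locking edges at frozen variables are *blue*.

A *cell* $x$ is a nonempty class of solutions with the same frozen configuration. Its *height* is $h(x)=\log|x|-a_n$.

A clause is *separated* by a partial assignment if it already has edges of both values. The unassigned variables and unseparated clauses form the *residual graph*. For a frozen configuration, its components are the *free components*, and each of their clauses has at least two free edges. A cell is *acyclic* if all its free components are trees.

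**Lemma 1.** Fix an assignment on $S$ for which $S$ is locked. For a solution $z$ extending it, the largest locked set is $S\cup\bigcup_CS_C$. Here $C$ ranges over residual components, and $S_C\subset C$ depends only on $z|_C$. If $C$ is a tree, then $S_C$ and $z|_{S_C}$ do not depend on $z$. If in addition every clause of $C$ has at least two edges in $C$, then $S_C=\emptyset$, every variable of $C$ takes both values, and the solutions of $C$ are connected by single flips.

*Proof.* A clause locking a variable outside $S$ is not separated by $S$. This gives the first claim.

In a tree, pass repeatedly from a variable of $S_C$ to the other variables of a clause locking it. This never backtracks, so it ends in $S$. The values on $S_C$ are therefore forced by $S$ through unit propagation, and every solution shares them. Propagation cannot start if every clause has at least two edges in $C$.

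In that case root $C$ at any variable and take a deepest clause. Given its parent, the allowed assignments of its children form a cube with at most one vertex removed. This set is connected, and it contains an assignment satisfying the clause for either value of the parent. Delete the clause and its children and use induction. ∎

Thus a cell is a product over its free components, and a tree component contributes all its solutions.

Let $\nu$ be the law of literals and belief-propagation messages on the infinite tree defined in [SS, §1.4]. Each edge $e=(v,a)$ carries a message $\dot m_e$ from $v$ and a message $\hat m_e$ from $a$, each a probability that $z_v=1$. The literals and incoming leaf messages of a gadget have law $\nu_H$. Running the recursion of §1.1 on decorated half-trees gives laws $\dot\nu,\hat\nu$, whose root messages have laws $\mu,\hat\mu$. Under $\nu$, the two half-trees at $e$ have law $\dot\nu\otimes\hat\nu$ reweighted by
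$$\big(\dot m_e\hat m_e+(1-\dot m_e)(1-\hat m_e)\big)^\lambda.\tag{2}$$
A variable receiving a message in $\{0,1\}$ is declared frozen to that value.

Call a cell *sparse* if it has at most $7n2^{-k}$ free variables and at most $7nd2^{-k}$ locking edges. Let $\mathbf x$ be the cell of a uniform solution, and write w.h.p. for "with probability $1-o(1)$". We use five known results.

* **(K1)** There is $C$ such that $\limsup_n\mathbb E\,\#\{x:h(x)\ge-T\}\le Ce^{\lambda T}$ for each fixed $T$. Indeed, $\mathbb E\sum_x|x|^\lambda=O(e^{n\lambda s^\star})$, and each unit interval of values of $\log|x|$ within $n^{1/3}$ of $ns^\star$ contributes $O(n^{-1/2}e^{n\lambda s^\star})$. See [NSS1, §3], quoted in [SS, §3].
* **(K2)** For each fixed $u$, the number of sparse acyclic cells with height in $[u,u+1)$ has bounded second moment. This is a weak form of the second moment estimate of [NSS1]; see also [NSS2, §1.3].
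* **(K3)** Both $\log Z-a_n$ and $h(\mathbf x)$ are tight ([NSS1, NSS2]; [SS, Proposition 3.1]).
* **(K4)** W.h.p. $\mathbf x$ is sparse, each of its free components has at most one cycle, and for every $j$ at most $n2^{-kj/4}$ of them have $j$ variables ([SSZ, Lemma 3.3]; [SS, Lemma 2.6]). In particular, all have size $O(\log n)$.
* **(K5)** At each fixed radius, the empirical law of neighbourhoods, decorated by the literals and the frozen configuration of $\mathbf x$, converges in probability to the corresponding marginal of $\nu$ ([SS, Theorems 2.8 and 2.14, Appendix B]).

We say that a statement holds for *high cells* if, for every fixed $T$, w.h.p. it holds for all cells of height at least $-T$. Bounds $O_P(1)$ are uniform over the same cells. By (K3), the fraction of solutions in such a cell is bounded below in probability. Hence (K4) and (K5) hold for high cells.

## 3. Messages and rewiring

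### 3.1 Messages of a cell

Following [SSZ], we recover messages from a frozen configuration. An edge $e=(v,a)$ is *rigid* if $v$ has a locking edge other than $e$. In that case let $m_e$ be the frozen value of $v$.

For a non-rigid $e$, the *cavity tree* $\tau_e$ consists of:

* the variable $v$;
* every clause $b\ne a$ at $v$ whose other rigid edges do not take both values;
* recursively, the cavity trees of the other non-rigid edges of each such $b$.

Let $m_e$ be the fraction of solutions of $\tau_e$ with $z_v=1$, the rigid edges being held at their values. If the exploration closes a cycle, put $m_e=\frac12$.

**Lemma 2.**

(a) Under $\nu$, almost surely all cavity trees are finite and $m_e=\dot m_e$.

(b) The law $\pi$ of $m_e$ satisfies $\mu/2\le\pi\le2\mu$. An edge is locking with probability $O(2^{-k})$. It is both locking and non-rigid with probability $O(4^{-k})$.

(c) The law $\mu$ charges $0,\frac12,1$, and points of $(0,1)$ arbitrarily close to $1$.

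*Proof.* (a) A clause sends a message in $\{0,1\}$ exactly when its other inputs are deterministic with a common edge value. It follows that $e$ is locking iff $\hat m_e\in\{0,1\}$, and rigid iff $\dot m_e\in\{0,1\}$. Clauses omitted from a cavity tree send $\frac12$. So $m_e=\dot m_e$ whenever $\tau_e$ is finite.

Put $f=\mu((0,1))$, and let $\gamma$ be the $\dot\nu$-probability of an infinite cavity tree. Let $\hat\gamma$ be the $\hat\nu$-probability that a clause has an input with an infinite cavity tree and no two rigid inputs of opposite values. Since $\hat z\in[1,2]$,
$$\hat\gamma\le4k\Big(\frac{1+f}2\Big)^{k-2}\gamma,\qquad\hat\mu(\tfrac12)\ge\tfrac14 .$$
At a variable, replacing one input by $\frac12$ reduces $\dot z$ by at most a factor $2$. Hence
$$\gamma\le2d\,\hat\gamma f/\hat\mu(\tfrac12)=O(k^22^{-k})\gamma,$$
and $\gamma=0$.

(b) The weight (2) is at most $1$. By symmetry and $\lambda\le1$, its average over $\hat m_e$ is at least $\frac12$. Also $\hat\mu(\{0,1\})\le4\cdot2^{-k}$ and $f\le7\cdot2^{-k}$. The claims follow.

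(c) We have $\mu(\frac12)>0$ because $\hat\mu(\frac12)>0$. Clause inputs $(u,1,\dots,1)$ produce odds $\bar u$. Two such clauses and $d-3$ messages $\frac12$ produce odds $\bar u^2$. Iterate, using symmetry. ∎

### 3.2 Profiles and limits

For cells $x^1,\dots,x^r$, the *type* of a copy of $H$ in $G$ is $(L,m^1,\dots,m^r)$. It records the literals and each cell's messages on the leaf edges. The *profile* $\Pi^H$ is the law of the type of a uniform copy, ordered by half-edge labels. Let $Q$ be the law of $(m_e^1,\dots,m_e^r)$ at a uniform edge.

By (K5) and Lemma 2, a high cell has $\Pi^H\to\nu_H$ and $Q\to\pi$, and its cavity tree at a uniform edge has size $O_P(1)$. This gives **locality**: changing the formula and the frozen configuration of a high cell at $o(n)$ places changes only $o(n)$ messages.

List the cells by decreasing height. By (K1), every subsequence has a further subsequence along which the heights, acyclicity indicators and profiles converge jointly in law. Discard indices whose height tends to $-\infty$, and call the result a *limit configuration*.

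Types form a countable set, and the one-cell profiles converge to probability laws. So all limiting profiles are probability laws, and in a Skorokhod coupling they converge in total variation. By (K3),
$$Ze^{-a_n}\longrightarrow\sum_xe^{h(x)}\in(0,\infty).\tag{3}$$

Limiting profiles are invariant under automorphisms of $H$, under flipping all literals of a clause, and under flipping a variable together with its literals. To see this, apply uniformly random relabellings and flips independently at all vertices of $G$. This preserves the law of $G$. By Chebyshev's inequality, it brings each profile within $o(1)$ of its symmetrization. In particular, each leaf has marginal $Q$, and $Q$ is invariant under complementing all coordinates.

### 3.3 Rewiring

Fix $H$ and $M$, and mark $M$ independent uniform copies of $H$. W.h.p. their neighbourhoods of any fixed radius are disjoint trees. Let $F$ be the formula obtained by deleting their clauses and non-leaf variables.

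A *rewiring* $\omega$ permutes the $M|\partial H|$ leaves among the leaf slots and flips some literals in the marked copies. Call the result $G^\omega$. If the copies are not disjoint trees, put $G^\omega=G$. Rewirings form a finite group, and each preserves the joint law of the formula and the marks.

A cell $y$ of $F$ is *tame* if every free component containing a leaf is a tree containing only one leaf. The leaves are then independent under the uniform measure on $y$; let $m(y)$ be their marginals. Let $y^\omega$ be the set of solutions of $G^\omega$ whose restriction to $F$ lies in $y$. If $\alpha_j$ records the literals and leaf marginals of the $j$th marked copy in $G^\omega$, then
$$|y^\omega|=|y|\prod_{j\le M}Z_H(\alpha_j).\tag{4}$$

**Lemma 3.**

(a) If $y$ is tame and $y^\omega\neq\emptyset$, then $y^\omega$ is a cell of $G^\omega$. It is acyclic iff $y$ is.

(b) Every high cell $x$ of $G$ equals $y^{\rm id}$ for a tame $y$. The vector $m(y)$ consists of the messages of $x$ on the leaf edges, and the free components of $y$ at the leaves have size $O_P(1)$.

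*Proof.* (a) Assign the frozen configuration of $y$ in $G^\omega$. The residual graph consists of a forest and the free components of $y$ containing no leaf. By Lemma 1, all solutions in $y^\omega$ have the same frozen configuration, which adds frozen variables only in that forest.

Conversely, locked sets of $F$ are locked in $G^\omega$. So the frozen configuration of a solution in $G^\omega$ determines that of its restriction to $F$.

(b) The cavity trees at the leaf edges have size $O_P(1)$. We may therefore assume that they lie well inside the tree neighbourhoods of the marks, which we root at the marked copies. Let $V_0$ consist of the deleted variables and the variables of these cavity trees. Let $S$ be the frozen set of $x$.

We claim that $S\setminus V_0$ is locked in $F$. Suppose a clause $b$ locking $u\in S\setminus V_0$ is marked or meets $V_0$. Then $b$ is the parent of $u$. The edge $(u,b)$ must be rigid, since otherwise $u$ would belong to a cavity tree. For unmarked $b$, this uses that all other edges of $b$ have one value. So $u$ is also locked by a child clause, and that clause avoids $V_0$.

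A variable of a cavity tree can be locked only by its parent clause. The root's parent clause has been deleted, so inductively all these variables are free in $F$. Thus the frozen set in $F$ is $S\setminus V_0$. The cavity trees are exactly the free components at the leaves, and (a) finishes the proof. ∎

Part (b) applies to all $G^\omega$ simultaneously. Leaf messages are tight in the discrete topology. So if one $y^\omega$ is high, then (4) shows that every nonempty $y^{\omega'}$ has height $O_P(1)$, and statements about high cells apply to it. By locality, **rewiring changes the profiles of surviving tuples by $o(1)$.**

## 4. Geometry of high cells

Call a cell *regular* if it satisfies the conclusions of (K4) and has:

* at least $nd/2$ blue edges;
* at most $n/(24k)$ variables with exactly one locking edge;
* at least $c_0n$ tree components consisting of two variables and one clause.

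For small $c_0>0$, high cells are regular by (K5) and Lemma 2. For the last item, note that a clause can have inputs $(\frac12,\frac12,1,\dots,1)$ with both entries $\frac12$ coming from one-variable cavity trees.

**Lemma 4.** The cyclic free components of high cells have size $O_P(1)$.

*Proof.* Take a regular cell of height at least $-T$ with a cyclic component of at least $R$ variables. Fix an edge $(v,a)$ on its cycle. Choose a component $v'-a'-v''$, in at least $c_0n$ ways. Exchange the variable ends of $(v,a)$ and $(v',a')$, keeping the literals in their slots.

The two components become one tree, with $v'$ and $v''$ as leaves. By Lemma 1 the same frozen configuration defines a cell of the new formula. Each solution of the cyclic component extends to the tree: set $z_{v'}=z_v$ and choose $z_{v''}$ suitably. The small component had three solutions, so the height falls by at most $\log3$.

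The switching is recovered from its image and the pair $(v',v'')$. By (K4), an image admits at most $n\sum_{j\ge R}j^22^{-kj/4}+O(\log^2n)$ such pairs. Double counting and (K1) bound the expected number of original cells by $C_T\sum_{j\ge R}j^22^{-kj/4}+o(1)$. ∎

For a solution $z$, let $D_x(z)$ be the set of frozen variables of $x$ at which $z$ disagrees with $x$. The next proof adapts the flippable-set argument of [Mo].

**Lemma 5.** Uniformly over high cells $x$ and solutions $z$ with $|D_x(z)|\le n/(48k^2)$, we have $|D_x(z)|=O_P(1)$. Moreover, every free component of $x$ with a clause adjacent to $D_x(z)$ has size $O_P(1)$.

*Proof.* Call a set $D$ of frozen variables *closed* if every clause locking a variable of $D$ has a blue edge to $D$. Since $z$ is a solution, $D_x(z)$ is closed.

Given $(G,x)$, permute the variable ends of the blue edges, adjusting literals so that each slot keeps its value. This preserves the cell, its height and its regularity. In expected counts over $(G,x)$ we may therefore take the permutation to be uniform.

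If $|D|=s$, then $J$ specified blue slots are all matched into $D$ with probability at most $(2s/n)^J$. Use two locking clauses for each variable of $D$, or one if it has only one. For $s\le n/(48k^2)$, the expected number of closed sets of size $s$ in a regular cell is at most
$$\frac1{s!}\Big(\frac n{24k}\cdot\frac{2ks}n+n\Big(\frac{2ks}n\Big)^2\Big)^s\le(e/6)^s\le2^{-s}.$$

By (K4), at most $\epsilon_Rn$ slots belong to clauses of free components with more than $R$ variables, where $\epsilon_R\to0$ as $R\to\infty$. Requiring one of these slots to be matched into $D$ multiplies the bound by $2s\epsilon_R$. Sum the first bound over $s\ge R$ and the second over all $s$, and apply (K1). ∎

**Corollary 6.** Consider two cells $x^1,x^2$ of a limit configuration. If $Q(1,0)=0$, then $m^1=m^2$ holds $Q$-almost surely, and the corresponding cells of $G$ lie w.h.p. in one cluster. If $Q(1,0)>0$, they lie w.h.p. in different clusters.

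*Proof.* By Lemmas 1 and 4, all solutions extending the frozen configuration of a high cell lie in one cluster.

Suppose $Q(1,0)=0$, so that also $Q(0,1)=0$. A variable frozen to opposite values in the two cells has at least $d-2$ edges rigid in both, so there are $o(n)$ such variables. By sparsity, every $z\in x^2$ has $|D_{x^1}(z)|\le7n2^{-k}+o(n)$. Lemma 5 improves this to $O_P(1)$.

Each variable in a tree component of $x^2$ takes both values, independently across components. So only $O_P(1)$ tree components of $x^2$ contain a frozen variable of $x^1$. Cyclic components contain $o(n)$ variables in total, by Lemma 4. Exchanging the roles of the cells, we see that their frozen configurations differ at $o(n)$ variables. Locality gives $m^1=m^2$.

Next take $z\in x^2$. Reset $D_{x^1}(z)$ to the frozen values of $x^1$, and reset the adjacent free components of $x^1$ to solutions. This changes $O_P(1)$ variables and gives a solution extending the frozen configuration of $x^1$. So the clusters coincide.

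If $Q(1,0)>0$, then $|D_{x^1}(z)|$ is of order $n$ for $z\in x^2$. A path from $x^1$ to $x^2$ with steps at most $\ell_n=o(n)$ would contradict Lemma 5. ∎

## 5. Pairwise independence

Call two cells of a limit configuration *equivalent* if $m^1=m^2$ holds $Q$-almost surely or $m^1=\bar m^2$ holds $Q$-almost surely.

**Proposition 7.** Almost surely, every inequivalent pair has $Q=\pi\otimes\pi$.

*Proof.* Steps 1–4 treat acyclic cells. Let $H$ be a clause. Absorb the literals by replacing $m_e$ with $\bar m_e$ when $L_e=1$, and put
$$\varphi(u)=1-\prod_{i\le k}u_i-\prod_{i\le k}\bar u_i .$$
A type $\alpha=(\alpha^1,\alpha^2)$ is now a $k$-tuple of message pairs. Its law $\Pi$ has edge marginal $Q$. Both one-cell marginals are proportional to $\varphi(u)^\lambda\prod\mu(u_i)$.

Call $\alpha$ *admissible* if $\varphi(\alpha^1),\varphi(\alpha^2)>0$, and then put $l(\alpha)=(\log\varphi(\alpha^1),\log\varphi(\alpha^2))$. A rewiring permutes the $kM$ message pairs in a list of types and complements some of them. Any type can be made admissible by complementing entries, since each cell excludes at most two of the $2^k$ choices.

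**Step 1: detailed balance.** Let $\Lambda$ be the intensity measure of $(h(x^1),h(x^2),\Pi)$ over ordered acyclic pairs in the limit configuration. By (K2) and Fatou's lemma, it is finite on bounded sets of heights.

Suppose $\omega$ turns admissible types $\alpha_1,\dots,\alpha_M$ into admissible types $\beta_1,\dots,\beta_M$. Put $\Delta=\sum l(\beta_j)-\sum l(\alpha_j)$. By Lemma 3, in any bounded window of heights, w.h.p. the acyclic pairs of $G$ with marked types $(\alpha_j)$ correspond bijectively to those of $G^\omega$ with marked types $(\beta_j)$. The correspondence shifts heights by $\Delta$ and changes $\Pi$ by $o(1)$.

The two limiting point processes thus agree in law after the shift. Taking expectations gives, for Borel sets $A$ and $B$,
$$\int_{A\times B}\prod_j\Pi(\alpha_j)\,d\Lambda=\int_{(A+\Delta)\times B}\prod_j\Pi(\beta_j)\,d\Lambda .$$
Disintegrate $\Lambda$ over $\Pi$ into nonzero locally finite measures $\Lambda_\Pi$ on $\mathbb R^2$. There are countably many lists of types. So for almost every $\Pi$, and all such lists,
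$$\prod_j\Pi(\alpha_j)\;\Lambda_\Pi=\prod_j\Pi(\beta_j)\;\Lambda_\Pi(\cdot+\Delta).\tag{5}$$
Fix such a $\Pi$.

**Step 2: product form.** Let $\mathcal S$ be the set of atoms of $Q$. Every admissible $\alpha\in\mathcal S^k$ has $\Pi(\alpha)>0$. Indeed, take $k$ types of positive probability, the $i$th containing the $i$th entry of $\alpha$. Rewire them into $\alpha$ and $k-1$ other admissible types, and apply (5).

The vectors $\Delta$ for which $\Lambda_\Pi(\cdot+\Delta)$ is a multiple of $\Lambda_\Pi$ form a closed subgroup of $\mathbb R^2$. The logarithm of the multiple is additive and continuous on it. It is therefore the restriction of a linear map $-\lambda_1\Delta_1-\lambda_2\Delta_2$, with $\lambda_1,\lambda_2\in\mathbb R$.

Put $g(\alpha)=\log\Pi(\alpha)-(\lambda_1,\lambda_2)\cdot l(\alpha)$. By (5), $\sum_jg(\alpha_j)$ depends only on the multiset of entries of the list, taken modulo complementation. Hence $g$ respects all integer relations among the count vectors of admissible types, and extends to a $\mathbb Q$-linear function of these vectors. So there is a complement-invariant $q:\mathcal S\to(0,\infty)$ such that, for admissible $\alpha$,
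$$\Pi(\alpha)=\varphi(\alpha^1)^{\lambda_1}\varphi(\alpha^2)^{\lambda_2}\prod_{i\le k}q(\alpha^1_i,\alpha^2_i).\tag{6}$$

The function $q$ is summable. To see this, fix $k-1$ entries that are neither all $0$ nor all $1$ in either coordinate. Both values of $\varphi$ are then bounded below, and we may sum (6) over the last entry.

Write $q(u,s)=q_1(u)K_u(s)$ with $K_u$ a probability law. Summing (6) over $\alpha^2$ and using the known marginal gives, whenever $\varphi(u)>0$ and all $\mu(u_i)>0$,
$$\Psi(u):=\int_{\varphi(s)>0}\varphi(s)^{\lambda_2}\prod_iK_{u_i}(ds_i)=c\,\varphi(u)^{\lambda-\lambda_1}\prod_i\frac{\mu(u_i)}{q_1(u_i)}.\tag{7}$$

**Step 3: the exponents.** If $Q(1,0)=0$ or $Q(1,1)=0$, the cells are equivalent. This is Corollary 6, applied after complementing one cell in the second case. So assume both are positive. Then $K_0$ and $K_1$ each charge both $0$ and $1$.

For $j\in\{0,1\}$, write $\Psi(u,j,1,\dots,1)=\int J_j(s)K_u(ds)$. For $s\in(0,1)$ we have $\min(s,\bar s)\le\varphi(s,\cdot)\le1$, and both bounds are attained on $\{0,1\}^{k-1}$. So $J_0(s)$ and $J_1(s)$ are both comparable to $\max\{1,\min(s,\bar s)^{\lambda_2}\}$. At $s\in\{0,1\}$ both are positive, and they are finite by (7) with first entry $0$.

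Thus $J_1/J_0$ is bounded above and away from zero. By (7), so is
$$\frac{\Psi(u,1,1,\dots,1)}{\Psi(u,0,1,\dots,1)}=\bar u^{\,\lambda-\lambda_1}$$
over atoms $u<1$ of $\mu$. Lemma 2(c) forces $\lambda_1=\lambda$. Symmetrically, $\lambda_2=\lambda$.

**Step 4: positivity.** Since $0<\lambda<1$, we have $(1-s)^\lambda=1-\sum_{j\ge1}c_js^j$ on $[0,1]$ with all $c_j>0$. Put $\sigma_{ij}(u)=\int s^i\bar s^jK_u(ds)$. Expand (7) at $(u,u',0,1,\dots,1)$, where $\varphi=1$. For a suitable positive function $\gamma$,
$$1=\gamma(u)\gamma(u')+\sum_{i+j\ge1}A_{ij}\,\sigma_{ij}(u)\sigma_{ij}(u'),\qquad A_{ij}=c_{i+j}\binom{i+j}i\sigma_{ij}(0)\sigma_{ij}(1)^{k-3}\ge0 .$$
Add the identities for $(u,u)$ and $(u',u')$, and subtract twice the one for $(u,u')$:
$$\big(\gamma(u)-\gamma(u')\big)^2+\sum_{i+j\ge1}A_{ij}\big(\sigma_{ij}(u)-\sigma_{ij}(u')\big)^2=0 .$$
Every $A_{i0}$ is positive. So all the laws $K_u$ have the same moments and coincide. Now (6) factorizes, and $Q=\pi\otimes\pi$.

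By compactness, we have shown that for acyclic high cells, $Q$ is within $o(1)$ of one of three laws: $\pi\otimes\pi$, the law of $(m,m)$, or the law of $(m,\bar m)$, where $m\sim\pi$.

**Step 5: free cycles.** Suppose that along a subsequence, with probability bounded below, two cells $x^1,x^2$ of height at least $-T$ have $Q$ at distance at least $\epsilon$ from these three laws. By Lemma 4 we may also require, for constants $R$ and $J$, that their free cycles have length at most $R$ and that $G$ has at most $J$ cycles of length at most $R$.

Choose an edge on each such cycle of $G$, and exchange its variable end with that of an independent uniform edge. Resample all literals in the clauses involved. Call the result $G'$, and let $V_1$ be the set of variables in the modified clauses.

W.h.p. the short cycles and the random edges are far apart, and every fixed-radius neighbourhood of $V_1$ in $G'$ is a forest. On the event that they are far apart and there are at most $J$ short cycles, the law of $G'$ has bounded density with respect to that of $G$. Indeed, a given set of $j$ exchanges has probability $O(n^{-j})$. A formula has $O(n^j)$ preimages, since each pair of new edges lies within distance $R$. So all our results on high cells apply to $G'$.

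Any two solutions of $G$ both solve $G'$ with probability at least $4^{-J}$. Hence, with probability bounded below, a fixed positive fraction of each $x^i$ survives. By (K3) for $G'$, there is $T'$ such that, still with probability bounded below, each $x^i$ shares a solution with a cell $y^i$ of $G'$ of height at least $-T'$. Fix $i$ and drop the superscript.

Let $V_2$ be the set of variables frozen in $x$ that lie in free components of $y$ avoiding $V_1$. A clause locking $v\in V_2$ in $x$ is unmodified and is not separated in $y$. Its other variables are therefore frozen in $y$ or belong to $V_2$. So $V_2$ together with the frozen set of $y$ is locked, and maximality gives $V_2=\emptyset$.

The same holds with $x$ and $y$ exchanged. By (K4), the two frozen configurations thus differ at $O(\log n)$ variables.

It also follows that a free component of $y$ avoiding $V_1$ is contained in a free component of $x$. It has no cycle, because every free cycle of $x$ was broken. A free component of $y$ meeting $V_1$ is w.h.p. a tree, by Lemma 4 and the absence of cycles near $V_1$.

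So $y^1,y^2$ are acyclic high cells. By locality their law $Q$ is within $o(1)$ of that of $x^1,x^2$. This contradicts Step 4. ∎

## 6. Mutual independence

Fix a gadget $H$ with $b$ leaves. Put
$$\rho=\frac{d\nu_H}{d(\mathsf U\otimes\pi^{\otimes b})},\qquad I_H=\int\log\rho\,d\nu_H .$$
By Lemma 2(b), $\rho$ is bounded. Hence $\log\rho$ is $\nu_H$-integrable. So is $\log Z_H$, because $Z_H^\lambda|\log Z_H|$ is bounded. For a tuple of cells, write $P_Q=\mathsf U\otimes Q^{\otimes b}$. Let $\mathrm{KL}$ denote relative entropy.

**Lemma 8.** Almost surely, every $r$-tuple in a limit configuration satisfies the following.

(a) $\mathrm{KL}(\Pi^H\,\|\,P_Q)\le rI_H$.

(b) If $H$ is a clause and $m^r$ is not independent of $(m^1,\dots,m^{r-1})$ under $Q$, then $\mathrm{KL}(\Pi^H\,\|\,P_Q)\le(r-1)I_H$.

*Proof.* Write $I=I_H$. Fix $T$, $\epsilon>0$ and a finitely supported function $f$ on types. Mark $M$ copies of $H$. "Typically" will mean with probability tending to one as $n\to\infty$ and then $M\to\infty$. Conditional on its orbit under rewiring, the marked formula is uniform on that orbit.

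*Counting cells of $F$.* Let $A$ be the set of lists $\alpha=(\alpha_1,\dots,\alpha_M)$ of one-cell types with
$$\Big|\sum_j\log Z_H(\alpha_j)-M\!\int\log Z_H\,d\nu_H\Big|\le\epsilon M,\qquad\sum_j\log\rho(\alpha_j)\le M(I+\epsilon).$$
Let $A'\subset A$ consist of the lists that remain in $A$ under at least a fraction $\delta=e^{-M(I+2\epsilon)}$ of rewirings.

The law $(\mathsf U\otimes\pi^{\otimes b})^{\otimes M}$ is invariant under rewiring, so it gives $A\setminus A'$ mass at most $\delta$. Hence $\nu_H^{\otimes M}(A\setminus A')\le e^{-\epsilon M}$. By the law of large numbers, $\nu_H^{\otimes M}(A')\to1$.

Let $\Gamma$ be the set of tame cells $y$ of $F$ such that some $y^\omega$ has height at least $-T$ and list in $A'$. It depends only on the orbit. Typically every cell of $G$ of height at least $-T$ comes from $\Gamma$.

By (4), each $y\in\Gamma$ gives a cell of height at least $-T-2\epsilon M$ for at least a fraction $\delta$ of rewirings. Distinct $y$ give distinct cells. So (K1) yields
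$$\limsup_n\mathbb E|\Gamma|\le C\delta^{-1}e^{\lambda(T+2\epsilon M)},$$
and typically $|\Gamma|\le e^{M(I+5\epsilon)}$.

*Proof of (a).* A tuple in $\Gamma^r$ assigns an $r$-vector of messages to each of the $bM$ leaves. Let $\hat Q$ be their empirical law, and suppose it has $s$ atoms.

A uniform ordering of these vectors is an i.i.d. sample from $\hat Q$ conditioned to have empirical law $\hat Q$. That is the most likely of at most $\binom{bM+s}s$ possible empirical laws. This number is at most $e^{\epsilon M}$ if $s\le c_\epsilon M$, for a suitable $c_\epsilon>0$. In that case, Markov's inequality shows that the joint types $\alpha_j$ after a uniform rewiring satisfy
$$\mathbb P\Big(\frac1M\sum_jf(\alpha_j)-\log P_{\hat Q}(e^f)\ge\theta\Big)\le e^{-M(\theta-\epsilon)}.\tag{8}$$
Take $\theta=r(I+5\epsilon)+2\epsilon$ and a union bound over $\Gamma^r$.

Now consider the tuples of cells of $G$ with heights at least $-T$. Their number is tight, and the marks are independent samples from their profiles. So in the double limit, $s/M\to0$, $\hat Q$ approaches $Q$, and $M^{-1}\sum_jf(\alpha_j)$ approaches $\Pi^H(f)$. Typically, therefore, all these tuples satisfy
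$$\Pi^H(f)-\log P_Q(e^f)\le r(I+5\epsilon)+3\epsilon .$$
This event does not involve $M$, so it holds w.h.p. Pass to the limit configuration and let $\epsilon\to0$. Taking the supremum over rational-valued $f$ gives (a), by the variational formula for relative entropy.

*Proof of (b).* Dependence is witnessed by an inequality
$$\big|Q\big(\psi(m^1,\dots,m^{r-1})\,\phi(m^r)\big)\big|>\eta,\tag{9}$$
where $|\psi|,|\phi|\le1$ and $\pi(\phi)=0$. Countably many choices of $(\psi,\phi,\eta)$ suffice; fix one.

Attach to $y\in\Gamma$ the vector $\Phi(y)=(\phi(m_e))_{e\in E(F)}$ in normalized $L^2$, computed in any nonempty $y^\omega$. The choice of $\omega$ changes it by $o(1)$.

Any two $y,y'\in\Gamma$ survive in a common $G^\omega$, since each excludes at most two literal vectors per marked clause. Apply Proposition 7 there. Either $\langle\Phi(y),\Phi(y')\rangle=o(1)$, or their messages agree on all but $o(n)$ edges, up to global complementation. The marks are uniform in each $G^\omega$. So in the second case, w.h.p. $m(y')$ equals $m(y)$ or its complement.

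Fix $y_1,\dots,y_{r-1}\in\Gamma$, and consider those $y_r$ for which the tuple survives and satisfies (9) in some $G^\omega$. Each $\Phi(y_r)$ has inner product at least $\eta-o(1)$ in absolute value with one fixed vector of norm at most $1$. By Bessel's inequality, at most $2\eta^{-2}$ of them can be pairwise asymptotically orthogonal. So these $y_r$ have at most $4\eta^{-2}$ distinct leaf vectors.

The event in (8) depends only on leaf vectors. For tuples satisfying (9), the union bound therefore needs only $4\eta^{-2}|\Gamma|^{r-1}$ terms. This replaces $r$ by $r-1$. ∎

**Proposition 9.** Almost surely, pairwise inequivalent cells $x^1,\dots,x^r$ satisfy, for every gadget $H$,
$$\Pi^H(L,m^1,\dots,m^r)=\mathsf U(L)\prod_{i\le r}\nu_H(m^i\mid L).\tag{10}$$

*Proof.* Put $\rho_i=\rho(L,m^i)$, so that $\Pi^H(\log\rho_i)=I_H$. If $Q=\pi^{\otimes r}$, the right side of (10) is $(\prod_i\rho_i)P_Q$. The relative entropy of $\Pi^H$ with respect to it is $\mathrm{KL}(\Pi^H\|P_Q)-rI_H$, which is at most $0$ by Lemma 8(a). So (10) holds.

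It remains to prove $Q=\pi^{\otimes r}$, by induction on $r$. The case $r=2$ is Proposition 7.

Let $r\ge3$, and suppose that any $r-1$ coordinates are independent but $Q\ne\pi^{\otimes r}$. Take $H$ to be a clause. For each $i$, the measure $P_i=(\prod_{j\ne i}\rho_j)P_Q$ has total mass one. Lemma 8(b) gives
$$\mathrm{KL}(\Pi^H\|P_i)=\mathrm{KL}(\Pi^H\|P_Q)-(r-1)I_H\le0 .$$
Thus $\Pi^H=P_1=P_2$, and $\rho_1=\rho_2$ holds $\Pi^H$-almost surely.

By (10) for two cells, $\rho_1$ and $\rho_2$ are independent given $L$. They must therefore be constant given $L$. But for $L=0$, the inputs $(\frac12,0,1,\dots,1)$ and $(\frac12,1,1,\dots,1)$ both have positive probability, and their values of $\rho$ have ratio $2^\lambda$. This is a contradiction. ∎

## 7. Proof of the Theorem

Fix a limit configuration. Give each equivalence class $\gamma$ the height $\log\sum_{x\in\gamma}e^{h(x)}$, and let $\xi$ be the point process of these heights. By (3), $\xi$ is locally finite and nonempty.

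By Corollary 6, the classes correspond to the sets $\mathcal C\cup\bar{\mathcal C}$, with $\mathcal C\neq\bar{\mathcal C}$. By (K3), cells of height below $-T$ carry negligible total mass as $T\to\infty$. So along our subsequence, $\sum_i\delta_{\log N_i-a_n}$ converges to $\xi$. Likewise $(N_i/Z)$ converges in $\ell^1$ to the ranked, normalized exponentials of the points of $\xi$.

**Part (A).** Mark one uniform clause and flip its last literal. For absorbed inputs $u$, let $u'$ be $u$ with its last entry complemented. By (4), the height of a cell with inputs $u$ changes by
$$a(u)=\log\frac{\varphi(u')}{\varphi(u)}\in[-\infty,\infty).$$
Equivalent cells have the same increment. By Proposition 9, the increments of the classes are i.i.d. and independent of $\xi$. Call their law $\kappa$.

The inputs have law proportional to $\varphi^\lambda\mu^{\otimes k}$, and the involution $u\mapsto u'$ preserves $\mu^{\otimes k}$. Therefore
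$$\kappa(-a)=e^{\lambda a}\kappa(a)\qquad(a\in\mathbb R).\tag{11}$$
The inputs $(0,1,\dots,1)$, $(\frac12,1,\dots,1)$ and $(\frac12,\frac12,1,\dots,1)$ show that $\kappa$ charges $0$, $\log2$ and $\log\frac43$.

Let $\xi_a$ consist of the points with increment $a$. By Lemma 3, the flip matches the surviving cells of the two formulas bijectively and preserves their limiting profiles. In a joint subsequential limit, it thus maps the classes with increment $a$ onto those with increment $-a$, shifting their heights by $a$. The two marked formulas have the same law, so for $a>0$,
$$(\xi_a+a,\ \xi_0)\overset d=(\xi_{-a},\ \xi_0).\tag{12}$$

We use three standard facts [Ka, Chapters 3–4].

* The law of a point process is determined by that of an independent $\theta$-thinning, for any $\theta>0$.
* A process that is a $\theta$-thinning for arbitrarily small $\theta$ is a Cox process (Mecke [Me]).
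* The law of a Cox process determines that of its directing measure.

Take $a=\log2$. By (11), (12) and the first fact, $\xi$ has the law of an $e^{-\lambda a}$-thinning of $\xi+a$. Iterating and using the second fact, $\xi$ is a Cox process. Let $\mathcal M$ be its directing measure.

Apply the third fact to (12), viewed on two copies of $\mathbb R$. For $a\in\{\log2,\log\frac43\}$ it gives
$$\big(\kappa(a)\mathcal M(\cdot-a),\ \kappa(0)\mathcal M\big)\overset d=\big(\kappa(-a)\mathcal M,\ \kappa(0)\mathcal M\big).$$
On the right, the first component is a fixed multiple of the second. So the same is true on the left, and $\mathcal M(\cdot-a)=e^{\lambda a}\mathcal M$ almost surely.

Thus $e^{\lambda h}\mathcal M(dh)$ is invariant under translation by $\log2$ and by $\log\frac43$. These generate a dense subgroup of $\mathbb R$, so $\mathcal M(dh)=We^{-\lambda h}dh$. Since $\xi$ is locally finite and nonempty, $0<W<\infty$.

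Changing $W$ only translates the process, so the normalized weights have law $\mathrm{PD}(\lambda)$. This limit does not depend on the subsequence, which proves (A).

**Part (B).** Apply Lemma 3 with $H=B_t$ and $M=p$. The uniform measure on a high cell has marginal $\bigotimes_jP_{L^j,m^j}$ on the marked balls, where $m^j$ is its vector of leaf messages on the $j$th ball. By Corollary 6, high cells in one cluster w.h.p. have the same leaf messages. Cells in the complementary cluster have the complementary messages. Low cells carry negligible mass.

Given the limit configuration, the types of the $p$ balls are independent samples from the profile. For representatives of distinct classes, this profile is (10). It is deterministic, so the types are independent of the weights. This proves the joint convergence in (B). Each of $\mathcal C_i$ and $\bar{\mathcal C}_i$ has limiting mass $w_i/2$, and summing over them gives (1). ∎
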